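\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Car}{\mathsf{c}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
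\newtheorem{ex}[equation]{Example}

\title{Lifting Frobenius Split Pairs to Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that every smooth projective Frobenius split variety lifts to characteristic zero. We prove this for varieties of dimension less than the characteristic that admit a splitting whose divisor has normal crossings support. The lifting is projective, is defined over the Witt vectors, and includes the divisor. We make no assumption on torsion in crystalline cohomology, on ordinarity, or on positivity of the anticanonical class.

In the same range of dimensions, it follows that every log Calabi--Yau pair with maximal boundary lifts, as does every Frobenius split variety with a smooth divisor in some $|(1-p^e)K_X|$. The proof applies to Deligne--Mumford stacks, so it also lifts actions of finite groups, including wild ones.
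\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Frobenius Split Varieties}
A variety $X$ over an algebraically closed field $k$ of characteristic $p>0$ is \emph{Frobenius split} if the map $\cO_X\to F^e_*\cO_X$ has an $\cO_X$-linear retraction $\sigma$ for some (equivalently, every) $e\geq 1$ \cite{MR}. Such a variety lifts to the Witt vectors of length two, see e.g.~\cite{Zd,AZ}. A folklore conjecture predicts that if $X$ is smooth and projective, then it lifts all the way to characteristic zero. We refer to the introductions of \cite{AZ} and \cite{BBKW} for this problem.

Bernasconi, Brivio, Kawakami, and Witaszek prove the conjecture for surfaces, even allowing normal singularities \cite{BBKW}. In higher dimensions, the general results that we know of concern the two extremes of positivity for $-K_X$. If $-K_X$ is ample, Akizuki--Nakano vanishing \cite{DI,Pe} kills the obstruction space. If $K_X$ is trivial, one may use forms of Serre--Tate theory, as developed by Mehta and Srinivas \cite{MS}, Achinger and Zdanowicz \cite{AZ}, and Brantner and Taelman \cite{BT}. These yield liftings under additional hypotheses, such as torsion-free crystalline cohomology or a stronger form of ordinarity.

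Our concern is the range between these extremes, where the obstruction space need not vanish and there is no volume form.

\subsection{Splittings with Normal Crossings}
Put $q=p^e$ and $W=W(k)$. If $X$ is smooth, a splitting $\sigma$ may be viewed as a section of $\omega_X^{1-q}$, see \S\ref{sec:pairs}. In particular, it has a divisor $\Div\sigma$.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:proj}]\label{thm:intro}
Let $X$ be a smooth projective variety of dimension $n$, with $2\leq n<p$. Suppose that $X$ has a Frobenius splitting whose divisor is supported on a normal crossings divisor $D$. Then $(X,D)$ lifts to a smooth projective scheme over $W$ with a relative normal crossings divisor. The lifting can be chosen so that any given finite set of line bundles lifts as well.
\end{thm}
\noindent The multiplicities of $\Div\sigma$ are unrestricted, and $D$ may have components along which $\sigma$ does not vanish. The theorem does not settle the whole conjecture: we leave open the case $p\leq n$, and the case in which every splitting has a divisor with worse singularities. See Remark \ref{rem:limits}.

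\subsection{Applications}
Our first application has no hypothesis involving Frobenius.

\begin{cor}[Corollary \ref{cor:logcy}]
Let $X$ be smooth and projective of dimension $n$, with $2\leq n<p$, and let $D\in|-K_X|$ be a simple normal crossings divisor with a zero-dimensional stratum. Then $(X,D)$ has a projective lifting over $W$.
\end{cor}

In the second, the divisor need not come from a splitting.

\begin{cor}[Corollary \ref{cor:smooth}]
Let $X$ be a smooth projective Frobenius split variety with $2\leq\dim X<p$. If $|(1-p^e)K_X|$ has a smooth member for some $e\geq 1$, then $X$ has a projective lifting over $W$.
\end{cor}

We can also lift symmetries, whether or not their order is prime to $p$.

\begin{cor}[Corollary \ref{cor:group}]
In the situation of Theorem \ref{thm:intro}, let $G$ be a finite group acting on $X$ and preserving $D$ and $\Div\sigma$. Then $(X,D)$ has a $G$-equivariant formal lifting over $W$. If $n+1<p$, it has a $G$-equivariant projective lifting.
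\end{cor}
\noindent Corollary \ref{cor:sing} gives a consequence for singular varieties.

\subsection{Organization}
We regard $\sigma^{1/(1-q)}$ as a volume form with values in a logarithmic crystal of rank one. This crystal is introduced in \S\ref{sec:prelim}. Its role is modeled on the connections attached to cyclic covers by Esnault and Viehweg \cite{EV}, and on the unobstructedness theorems for pairs in characteristic zero \cite{KKP,Ia,Sa}.

In \S\ref{sec:hodge} we show that a lifting modulo $p^{m+1}$ forces Hodge--de Rham degeneration modulo $p^m$. The method, a count of lengths using divided Frobenius, is that of Fontaine--Messing \cite{FM}, Kato \cite{Ka1}, and Deligne--Illusie \cite{DI}. We give a full proof because we need coefficients, and because we can afford to lose only one power of $p$.

In \S\ref{sec:volume} we describe liftings in terms of the crystalline classes of their volume forms. For varieties with trivial canonical bundle this point of view is well established, see \cite{De,ESB,AZ,BT}. We then use the splitting to produce an integral class reducing to the volume form of $X$.

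These results are combined in \S\ref{sec:lift}. In the presence of torsion, a lifting modulo $p^m$ need not extend. We give a rule for choosing the successive liftings under which each of them does.

\subsection{An Example: Blowups of $\PP^3$}\label{sec:example}
Let $p\geq 5$, and let $S\subset\PP^3$ be the Fermat quartic. Choose smooth curves on $S$ whose classes span $\Pic(S)\otimes\QQ$. Blow them up one after another, each time inside the strict transform of $S$. We obtain a smooth threefold $X$ with an anticanonical divisor $D\cong S$.

If $p\equiv 1\pmod 4$, the monomial $(x_0x_1x_2x_3)^{p-1}$ occurs in the $(p-1)$st power of the Fermat equation. Thus $(p-1)D$ is the divisor of a splitting, and $(X,D)$ lifts.

If $p\equiv 3\pmod 4$, then $S$ has Picard number $22$. Since $H^2(X,\cO_X)=0$, all line bundles on $X$ extend to any formal lifting. A lifting of $(X,D)$ would therefore produce a K3 surface of Picard number $22$ in characteristic zero, which is impossible. So a smooth anticanonical divisor does not by itself guarantee that the pair lifts.

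\section{Preliminaries}\label{sec:prelim}
Throughout, $k$ is algebraically closed of characteristic $p$, and $W_m=W/p^m$. We fix an integer $n$ with $2\leq n<p$. In particular, $p$ is odd.

\subsection{Pairs and Splittings}\label{sec:pairs}
A \emph{pair} $(X,D)$ consists of a connected smooth proper Deligne--Mumford stack $X$ of dimension $n$ over $k$, and a reduced normal crossings divisor $D$. Coherent sheaves on $X$ have finite-dimensional cohomology in each degree \cite{Ol}. Stacks are needed only for Corollary \ref{cor:group}. All sheaves are taken in the \'etale topology, and $\Omega^i$ always denotes forms with logarithmic poles along $D$ or its liftings. Thus $\Omega^n_X=\omega_X(D)$.

Let $q=p^e$. A \emph{splitting} is an additive map $\sigma:\cO_X\to\cO_X$ with $\sigma(a^qb)=a\sigma(b)$ and $\sigma(1)=1$. Maps satisfying the first condition correspond to sections of $\omega_X^{1-q}$, which we denote by the same letter \cite[\S1.3]{BK}. If $\Car$ is the Cartier operator and $\theta$ is a rational $n$-form, the correspondence is given by
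\begin{equation}\label{eq:trace}
\sigma(f)\,\theta=\Car^e(f\cdot\sigma\cdot\theta^q).
\end{equation}
Since $\sigma(1)=1$, every multiplicity of $\Div\sigma$ is at most $q-1$.

Until the end of \S\ref{sec:main}, we fix a pair $(X,D)$ and a splitting $\sigma$ whose divisor is supported on $D$. A \emph{lifting} of $(X,D)$ over $W_m$ is a smooth lifting of $X$ with a relative normal crossings divisor lifting $D$. The following is well known, see \cite{Zd,AZ}.

\begin{lemma}\label{lemma:w2}
The pair $(X,D)$ has a lifting over $W_2$.
\end{lemma}
\begin{proof}
Composing $\sigma$ with $F^{e-1}$ gives a retraction $\sigma_1$ of $\cO_X\to F_*\cO_X$. The quotient of $W_2\cO_X$ by the ideal $V(\ker\sigma_1)$ is an extension of $\cO_X$ by a free $\cO_X$-module generated by $V(1)=p$. It is therefore flat over $W_2$. We lift the branches of $D$ using the Teichm\"uller representatives of their local equations.
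\end{proof}

\subsection{Liftings as Descent Data}\label{sec:descent}
Fix an \'etale surjection $U\to X$ with $U$ affine. We may assume that each component of $U$ is \'etale over $\mathbb{A}^n$, with $D$ the preimage of a union of coordinate hyperplanes. Let $P$ be the resulting $p$-adic formal lifting of $(U,D)$ over $W$. Raising coordinates to the $p$th power gives a lifting $\varphi$ of Frobenius on $P$.

Let $U_s$ be the $(s+1)$-fold fiber product of $U$ over $X$. It is affine. Each projection $\pr_i:U_s\to U$ lifts uniquely to an \'etale map $\pr_i^*P\to P$, and we set $P_s=\pr_0^*P$.

Since $U$ is affine, the restriction to $U$ of any lifting $Y$ over $W_m$ is isomorphic to $P/p^m$. We include such an isomorphism in the data of $Y$. A lifting is then the same as an isomorphism of pairs
\[
g:\pr_0^*P/p^m\longrightarrow\pr_1^*P/p^m
\]
which lifts the identity of $U_1$ and satisfies the cocycle condition on $U_2$. It determines a simplicial scheme with terms $Y_s=P_s/p^m$, together with simplicial maps
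\[
g_s:Y_s\to P^{s+1}.
\]

\subsection{The Crystal of a Splitting}\label{sec:crystal}
By a \emph{crystal} we mean a locally free crystal on the log crystalline site of $(X,D)$ over $W$, see \cite[\S\S5--6]{Ka2}. A divisor $A$ supported on $D$ defines a crystal $\cO(A)$. On a local lifting, it is the sheaf of the lifted divisor with the connection $d$. We have $F^*\cO(A)=\cO(pA)$.

Set $E_0=(\Omega^n_X)^{-1}$, and let $\eta$ be the tautological generator of $\Omega^n_X\otimes E_0$. The multiplicities of
\[
B=(q-1)D-\Div\sigma
\]
lie between $0$ and $q-1$. Expanding them in base $p$, we write
\[
B=p^{e-1}A_0+p^{e-2}A_1+\cdots+A_{e-1},
\]
where the multiplicities of each $A_r$ lie between $0$ and $p-1$. The section $\sigma$ trivializes $E_0^{q-1}(B)$. Since $q-1$ is prime to $p$, this $(q-1)$st root $E_0$ of $\cO_X(-B)$ extends uniquely to a $(q-1)$st root $\mathcal{K}$ of the crystal $\cO(-B)$. By the same uniqueness, the isomorphism $E_0^q(B)\cong E_0$ given by $\sigma$ extends to $F^{e*}\mathcal{K}\otimes\cO(B)\cong\mathcal{K}$.

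We will need the freedom to modify $\mathcal{K}$. Put $\Lambda=W(\FF_q)$. A \emph{twist} is a rank one $\Lambda$-local system $\LL$ on $X$ with a trivialization modulo $p$. Given a twist, define
\[
\cE_0=\mathcal{K}\otimes_\Lambda\LL,\qquad \cE_{r+1}=F^*\cE_r\otimes\cO(A_r).
\]
Then $\cE_e\cong\cE_0$. We set $\cE=\bigoplus_{r\in\ZZ/e}\cE_r$, and write $E=\bigoplus E_r$ for its value on $X$, which does not depend on $\LL$. The maps $\cO\to\cO(A_r)$ define a Frobenius map $F^*\cE\to\cE$.

\begin{lemma}\label{lemma:cartier}
The inverse Cartier operator induces isomorphisms
\[
\Omega^i_X\otimes E_r\longrightarrow\mathcal{H}^i(\Omega^\bullet_X\otimes E_{r+1}).
\]
Let $\Car:\Omega^n_X\otimes E_{r+1}\to\Omega^n_X\otimes E_r$ be the resulting surjection. Then $\Car^e(f\eta)=\sigma(f)\eta$.
\end{lemma}
\begin{proof}
If the multiplicities of $A$ lie between $0$ and $p-1$, the inclusion $\Omega_X^\bullet\to\Omega_X^\bullet(A)$ is a quasi-isomorphism \cite[Lemma 3.3]{Ha}. As $F^*E_r$ has local horizontal generators, the first claim reduces to the logarithmic Cartier isomorphism. For the second, observe that the generator $\eta$ of
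\[
\Omega^n_X\otimes E_e=\omega_X^{1-q}(-\Div\sigma)
\]
is $\sigma$, and apply \eqref{eq:trace}.
\end{proof}

\begin{ex}[Continuation of \S\ref{sec:example}]
For the split threefold of \S\ref{sec:example} we have $q=p$ and $B=0$, so $\mathcal{K}$ is trivial. If we add a general very ample divisor $H$ to $D$, then $B=(p-1)H$ and $\mathcal{K}\cong\cO(-H)$.
\end{ex}

\section{The Hodge Filtration of a Truncated Lifting}\label{sec:hodge}
In this section the twist $\LL$ is arbitrary.

\subsection{Crystalline Complexes}\label{sec:complexes}
Let $\cD_s$ be the ring of the $p$-adically completed log divided power envelope of $U_s\to P^{s+1}$. This map is \'etale locally an immersion. Let $J\subset\cD_s$ be the ideal of $U_s$; it contains $p$. We write $\Omega^\bullet_{\cD_s}\otimes\cE$ for the de Rham complex of $\cE$ on $\cD_s$, and define
\[
C=\Tot\big(\Omega^\bullet_{\cD_s}\otimes\cE\big)_{s\geq 0},\qquad
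N=\Tot\big(J^{[n-\bullet]}\Omega^\bullet_{\cD_s}\otimes\cE\big)_{s\geq 0}.
\]
These complexes are $p$-adically complete and torsion free, and $C$ computes the log crystalline cohomology of $\cE$. Let $\iota:N\to C$ be the inclusion. The summands corresponding to $\cE_r$ are denoted by $C_r$ and $N_r$.

For a lifting $Y$ over $W_m$, let $K_Y$ be the total complex of $\Gamma(Y_s,\Omega^i\otimes\cE)$. Its differential is $\delta+\nabla$, where $\delta$ is the \v{C}ech differential. The \emph{Hodge filtration} $F^iK_Y$ is the filtration by the degree of forms. Pulling back along the maps $g_s$ gives
\[
\res_Y:C/p^m\to K_Y.
\]

We recall the filtered Poincar\'e lemma in the form that we will use, see \cite[\S6]{BO} and \cite[\S6]{Ka2}. Extend $g_s$ to a map $\tilde g:P_s\to P^{s+1}$ of log formal schemes whose first component is the given map $P_s\to P$. Then $\cD_s$ is a completed divided power polynomial algebra over $\cO(P_s)$, in variables $\xi$ vanishing along $\tilde g$. Let $I=(p^a)$ with $a\geq1$, and let $\cI$ be generated by $I$ and the divided powers of the variables $\xi$. For each $b$, integration in these variables shows that
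\begin{equation}\label{eq:poincare}
I^{[b-\bullet]}\Omega^\bullet_{P_s}\otimes\cE\longrightarrow\cI^{[b-\bullet]}\Omega^\bullet_{\cD_s}\otimes\cE
\end{equation}
is a homotopy equivalence with left inverse $\tilde g^*$. The same is true with $W$ replaced by any $W_j$. Taking $b=0$, we see that $\res_Y$ is a quasi-isomorphism.

We will use repeatedly that
\begin{equation}\label{eq:pd}
p^j/j!\in p^bW\qquad\text{whenever } b\leq j\text{ and } b\leq p-1.
\end{equation}
The Frobenius lifting of $P^{s+1}$ and the map $F^*\cE\to\cE$ induce a semilinear endomorphism $\varphi$ of $C$. It sends $J$ into $p\cD_s$, and it is divisible by $p^i$ on $i$-forms. By \eqref{eq:pd} and $n<p$, it is divisible by $p^n$ on $N$. We set $\Phi=p^{-n}\varphi:N\to C$.

\begin{lemma}\label{lemma:phi}
The map $\Phi:N/p^j\to C/p^j$ is a quasi-isomorphism for every $j$.
\end{lemma}
\begin{proof}
We may assume $j=1$ and work on a single $U_s$. The map \eqref{eq:poincare} commutes with $\varphi$, so we may replace $\cD_s$ by $P_s$. Dividing by $p^{n-i}$ in degree $i$ identifies $p^{n-\bullet}\Omega^\bullet_{P_s}\otimes\cE$ with $(\Omega^\bullet_{P_s}\otimes\cE,p\nabla)$. Under this identification $\Phi$ is $p^{-i}\varphi$ on $i$-forms. Modulo $p$ it induces the inverse Cartier operator, and Lemma \ref{lemma:cartier} applies.
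\end{proof}

Let $\widehat K_Y$ have the same terms as $K_Y$, but with differential $\delta+p\nabla$.

\begin{lemma}\label{lemma:rho}
If $Y$ is a lifting over $W_{m+1}$, there is a quasi-isomorphism $N/p^j\to\widehat K_Y/p^j$ for every $j\leq m$.
\end{lemma}
\begin{proof}
Choose any extension $\tilde g:P_s\to P^{s+1}$ of $g_s$. By \eqref{eq:pd}, we may define
\[
\rho=p^{i-n}\tilde g^*:J^{[n-i]}\Omega^i_{\cD_s}\otimes\cE\longrightarrow\Gamma(Y_s,\Omega^i\otimes\cE)/p^m
\]
for $i\leq n$. We set $\rho=0$ for $i>n$. Then $\rho\nabla=p\nabla\rho$.

We claim that $\rho$ is independent of $\tilde g$. Modulo $p^{m+1}$, the map $\tilde g^*$ is determined by $g_s$. The ideal $J^{[b]}$ is topologically generated by products $\prod x_l^{[a_l]}$ with $x_l\in J$ and $\sum a_l\geq b$. Write $\tilde g^*x_l=pu_l$, so that $u_l$ is determined modulo $p^m$. Then
\[
p^{-b}\,\tilde g^*\prod x_l^{[a_l]}=\frac{p^{\sum a_l-b}}{\prod a_l!}\prod u_l^{a_l}.
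\]
For $b\leq n$ the coefficient is integral by \eqref{eq:pd}, which proves the claim.

The simplicial maps between the $Y_s$ extend to maps between the $P_s$, so the claim implies that $\rho$ commutes with $\delta$. On each $U_s$, composing $\rho$ with \eqref{eq:poincare} gives the identification used in the proof of Lemma \ref{lemma:phi}. Thus $\rho$ is a quasi-isomorphism modulo $p^j$.
\end{proof}

\subsection{Degeneration}
\begin{prop}\label{prop:degen}
Let $Y$ be a lifting over $W_{m+1}$ and let $j\leq m$. Then the Hodge spectral sequence of $K_Y/p^j$ degenerates at $E_1$. Equivalently, all the maps
\[
H^*(F^iK_Y/p^j)\to H^*(K_Y/p^j)
\]
are injective.
\end{prop}
\begin{proof}
We use induction on $j$, the case $j=0$ being empty. Assume the statement for some $j<m$. We first show that the spectral sequence of $\widehat K_Y/p^{j+1}$ degenerates.

Let $x_0$ be a $\delta$-cocycle of $i$-forms modulo $p^{j+1}$. By induction, its reduction is the leading term of a cocycle $x_0+x_1+x_2+\cdots$ of $K_Y/p^j$, where $x_l$ is a cochain of $(i+l)$-forms. This means that $\nabla x_{l}+\delta x_{l+1}\equiv0$ modulo $p^j$. Hence
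\[
x_0+px_1+p^2x_2+\cdots
\]
is a cocycle of $\widehat K_Y/p^{j+1}$ with leading term $x_0$, as required.

The complexes $K_Y/p^{j+1}$ and $\widehat K_Y/p^{j+1}$ have the same $E_1$-terms, and these have finite length. By Lemmas \ref{lemma:phi} and \ref{lemma:rho}, their cohomology has the same length in each degree. The spectral sequence of $K_Y/p^{j+1}$ therefore degenerates as well.
\end{proof}

By Lemma \ref{lemma:w2}, the proposition always applies to $K_X$. From now on we are mainly interested in the summand $\cE_0$, and we write $K_{Y,0}$ for the corresponding summand of $K_Y$. We introduce the following notation:
\begin{itemize}
\item $\bar H^i=H^i(C_0/p)=H^i(K_{X,0})$;
\item $\bar F^i\subseteq\bar H^i$ is the subspace $H^i(F^{n-1}K_{X,0})$;
\item $Z_a\subseteq\bar H^n$ is the image of $H^n(C_0/p^a)$;
\item $\beta_a:H^n(C_0/p^a)\to\bar H^{n+1}$ is the Bockstein map, whose kernel is the image of $H^n(C_0/p^{a+1})$.
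\end{itemize}
None of these depends on a lifting.

\begin{cor}\label{cor:strict}
Suppose that $(X,D)$ lifts over $W_{a+2}$. If $z\in H^n(C_0/p^a)$ satisfies $\beta_a(z)\in\bar F^{n+1}$, then the reduction of $z$ lies in $\bar F^n+Z_{a+1}$.
\end{cor}
\begin{proof}
Let $Y$ be such a lifting, and write $K=K_{Y,0}$ and $K'=F^{n-1}K$. We regard $y=\beta_a(z)$ as an element of $H^{n+1}(K'/p)$. Its image under $p^a:K'/p\to K'/p^{a+1}$ vanishes in $H^{n+1}(K/p^{a+1})$. By Proposition \ref{prop:degen}, it already vanishes in $H^{n+1}(K'/p^{a+1})$. So $y$ is the Bockstein of some $z'\in H^n(K'/p^a)$. The reduction of $z'$ lies in $\bar F^n$, and $z-z'$ lifts modulo $p^{a+1}$.
\end{proof}

\section{Volume Forms}\label{sec:volume}
\subsection{Periods}
\begin{defn}
A \emph{volume form} on a lifting $Y$ over $W_m$ is a global section $\eta_Y$ of $\Omega^n_Y\otimes\cE_0$ reducing to $\eta$. Its \emph{period} is its class
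\[
[\eta_Y]\in H^n(K_{Y,0})=H^n(C_0/p^m).
\]
\end{defn}

\begin{prop}\label{prop:period}
Let $(Y,\eta_Y)$ be a lifting with volume form over $W_m$, where $m\geq1$.
\begin{enumerate}
\item\label{item:in} We have $\beta_m[\eta_Y]\in\bar F^{n+1}$.
\item\label{item:ext} If $\beta_m[\eta_Y]=0$, then $(Y,\eta_Y)$ extends over $W_{m+1}$. Moreover, there is a class $w\in H^n(C_0/p^{m+1})$ such that every element of $w+p^m\bar F^n$ is the period of an extension.
\end{enumerate}
\end{prop}

To prove the proposition, we first identify a complex whose classes give extensions. Let $\cI$ be the kernel of $\cD_s/p^{m+1}\to\cO(Y_s)$, and set
\[
Q=\Tot\big(\cI^{[n-\bullet]}\Omega^\bullet_{\cD_s}\otimes\cE_0\big)\subseteq C_0/p^{m+1}.
\]
Restriction to $Y$ is a surjection $Q\to F^nK_{Y,0}$. Since $p$ is odd, the ideal $(p^m)$ of $W_{m+1}$ satisfies $(p^m)^{[2]}=0$.

\begin{lemma}\label{lemma:glue}
Let $w\in H^n(Q)$ restrict to $\eta_Y$. Then the image of $w$ in $H^n(C_0/p^{m+1})$ is the period of an extension of $(Y,\eta_Y)$ over $W_{m+1}$.
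\end{lemma}
\begin{proof}
Represent $w$ by a cocycle $(w_0,\ldots,w_n)$ with $w_s\in\cI^{[s]}\Omega^{n-s}_{\cD_s}\otimes\cE_0$. Then $w_0$ is an $n$-form on $P/p^{m+1}$ lifting $\eta_Y$, and
\begin{equation}\label{eq:cocycle}
\nabla w_1=\pm(\pr_1^*w_0-\pr_0^*w_0),\qquad \nabla w_2=\pm\delta w_1.
\end{equation}

Let $g$ be the descent datum of $Y$. Its extensions $g'$ to isomorphisms of pairs modulo $p^{m+1}$ form a torsor under the logarithmic vector fields on $U_1$. For each of them, the $(n-1)$-form $(1,g')^*w_1$ is divisible by $p^m$. Suppose we change $g'$ by a vector field $\theta$. By Taylor's formula and $(p^m)^{[2]}=0$, this form changes by
\[
p^m\big(i_\theta\nabla w_1+\nabla i_\theta w_1\big)\big|_{U_1},
\]
where $\theta$ acts in the second factor. The second summand vanishes, since the coefficients of $w_1$ lie in $\cI$. By \eqref{eq:cocycle}, the first is $\pm i_\theta\eta$. Now $\theta\mapsto i_\theta\eta$ is an isomorphism from the logarithmic tangent sheaf to $\Omega_X^{n-1}\otimes E_0$. Hence there is a unique $g'$ with
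\[
(1,g')^*w_1=0,
\]
and it remains unique after \'etale base change.

On $U_2$, pull back the second equation of \eqref{eq:cocycle} along $(1,g'_{01},g'_{12}g'_{01})$. The form $w_2$ pulls back to zero, because $\cI^{[2]}$ does. Two of the three terms of $\delta w_1$ pull back to zero by the choice of $g'$. The remaining term shows that $g'_{12}g'_{01}$ has the property characterizing $g'_{02}$. Thus $g'$ satisfies the cocycle condition, and defines a lifting $Y'$ extending $Y$.

By construction, $\res_{Y'}$ sends our cocycle to $(w_0,0,\ldots,0)$. So $w_0$ descends to a volume form on $Y'$ with the required period.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:period}]
Let $R$ be the kernel of $Q\to F^nK_{Y,0}$, and let $R'$ be the kernel of $C_0/p^{m+1}\to K_{Y,0}$. Let $\bar N\subseteq C_0/p$ be the image of the subcomplex defined by the ideals $J^{[n-1-\bullet]}$. Multiplication by $p^m$ gives maps $C_0/p\to R'$ and $\bar N\to R$.

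By \eqref{eq:poincare}, on each $U_s$ the complex $Q$ is equivalent to
\[
p^m\Omega^{n-1}\otimes\cE_0\longrightarrow\Omega^n\otimes\cE_0\qquad\text{on }P_s/p^{m+1},
\]
and $\bar N$ is equivalent to $\Omega^{\geq n-1}_{U_s}\otimes E_0$. It follows that both multiplication maps are quasi-isomorphisms, as is $\res_X:\bar N\to F^{n-1}K_{X,0}$. We obtain a commutative diagram with exact rows:
\[
\begin{tikzcd}
\bar F^n\arrow[r]\arrow[d,hook]&H^n(Q)\arrow[r]\arrow[d]&H^0(Y,\Omega^n_Y\otimes\cE_0)\arrow[r]\arrow[d]&\bar F^{n+1}\arrow[d,hook]\\
\bar H^n\arrow[r,"p^m"]&H^n(C_0/p^{m+1})\arrow[r]&H^n(C_0/p^m)\arrow[r,"\beta_m"]&\bar H^{n+1}.
\end{tikzcd}
\]
This proves (\ref{item:in}). If $\beta_m[\eta_Y]=0$, then $\eta_Y$ comes from $H^n(Q)$, and its preimage may be changed by any element of $\bar F^n$. Lemma \ref{lemma:glue} now gives (\ref{item:ext}).
\end{proof}

\subsection{An Integral Class}
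We next choose the twist. Note that $\res_X$ maps $N$ onto $F^nK_X$. We denote this map by $\pi$.

\begin{prop}\label{prop:v}
For a suitable twist $\LL$, there is a class $v\in H^n(N_0)$ with $\pi(v)=\eta$.
\end{prop}
\begin{proof}
We use a syntomic complex, as in \cite{FM,Ka1}. Start with the trivial twist. Regard $N/p^m$ and $C/p^m$ as coming from complexes of \'etale sheaves on $U_\bullet$, and let $\cS_m$ be the mapping fiber of
\[
\Phi-\iota:N/p^m\to C/p^m.
\]
This is a complex of $\Lambda$-modules, where $\lambda\in\Lambda$ acts on the $r$th summand through its $r$th Frobenius conjugate.

We first compute $\cS_1$. Extend $\Car$ by zero on forms of degree less than $n$. Since $\Phi$ induces the inverse Cartier operator, the square
\[
\begin{tikzcd}[column sep=huge]
N/p\arrow[r,"\res_X\circ(\Phi-\iota)"]\arrow[d,"\pi"']&\Omega_X^\bullet\otimes E\arrow[d,"\Car"]\\
\Omega^n_X\otimes E[-n]\arrow[r,"1-\Car"]&\Omega^n_X\otimes E[-n]
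\end{tikzcd}
\]
commutes. The vertical maps are surjective. On $\ker\pi$ the top map is $\res_X\circ\Phi$, which is a quasi-isomorphism $\ker\pi\to\ker\Car$ by Lemma \ref{lemma:phi}. Hence $\cS_1$ is equivalent to the fiber of $1-\Car$. The operator $\Car$ permutes the $e$ summands cyclically. By Lemma \ref{lemma:cartier}, the kernel and cokernel of $1-\Car$ are thus those of
\[
1-\sigma:\cO_X\to\cO_X.
\]
This map is surjective, since it sends $f^q$ to $f^q-f$. Writing $\nu$ for its kernel, we conclude that $\cS_1\simeq\nu[-n]$. By induction, $\cS_m\simeq\nu_m[-n]$ for sheaves $\nu_m$ of $\Lambda/p^m$-modules on $X$, and there are exact sequences
\[
0\longrightarrow\nu\xrightarrow{\ p^m\ }\nu_{m+1}\longrightarrow\nu_m\longrightarrow0.
\]

Since $\sigma(1)=1$, the sheaf $\nu$ contains $\FF_q$. On the finite-dimensional space $H^i(X,\cO_X)$ we have $\sigma F^e=1$, so $\sigma$ and $F^e$ are mutually inverse. As $k$ is algebraically closed, $1-F^e$ and $1-\sigma$ are both surjective on this space. They also have the same kernel. Therefore $H^i(X,\FF_q)\to H^i(X,\nu)$ is an isomorphism for all $i$, and in particular
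\[
H^1(X,\nu/\FF_q)=0.
\]

We now construct compatible subsheaves $\mathbb{M}_m\subseteq\nu_m$, locally free of rank one over $\Lambda/p^m$, starting with $\mathbb{M}_1=\FF_q$. Locally, choose a generator of $\mathbb{M}_m$ reducing to $1$. Any lift of it to $\nu_{m+1}$ generates a free $\Lambda/p^{m+1}$-module. Two lifts generate the same subsheaf exactly when they differ by a section of $p^m\FF_q$. The local choices for $\mathbb{M}_{m+1}$ thus form a torsor under $\nu/\FF_q$, and this torsor is trivial.

Let $\LL$ be the dual of the local system $(\mathbb{M}_m)_m$. Twisting by $\LL$ replaces $\nu_m$ by $\nu_m\otimes\mathbb{M}_m^{-1}$. These sheaves have compatible global sections reducing to $1\in\nu$. Their images in the groups $H^n(N_0/p^m)$ form a compatible system of classes which $\pi$ maps to $\eta$. All cohomology groups of $N_0/p^m$ have finite length, so this system comes from $H^n(N_0)$.
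\end{proof}

We fix $\LL$ and $v$ as in Proposition \ref{prop:v}.

\begin{cor}\label{cor:start}
There is a lifting with volume form over $W_2$ whose period is the reduction of $\iota(v)\in H^n(C_0)$.
\end{cor}
\begin{proof}
The class $\iota(v)$ reduces to $[\eta]$, so $\beta_1[\eta]=0$. Let $w$ be as in Proposition \ref{prop:period}(\ref{item:ext}), and let $(Y,\eta_Y)$ be a lifting over $W_2$ with period $w$. Since $J^{[2]}$ maps to zero in $\cO(Y_s)$, the map $\res_Y$ sends $N_0$ into
\[
F^nK_{Y,0}+pF^{n-1}K_{Y,0}.
\]
Let $u$ be the image of a cocycle representing $v$. As $\pi(v)=\eta$, we have $u-\eta_Y=pz$ for a cocycle $z$ of $F^{n-1}K_{X,0}$. So the reduction of $\iota(v)$ lies in $w+p\bar F^n$, and is a period.
\end{proof}

\section{Lifting to the Witt Vectors}\label{sec:lift}
\subsection{The Main Theorem}\label{sec:main}
\begin{thm}\label{thm:main}
Let $X$ be a connected smooth proper Deligne--Mumford stack of dimension $n$ over $k$, with $2\leq n<p$. Suppose that $X$ has a splitting whose divisor is supported on a normal crossings divisor $D$. Then $(X,D)$ has a formal lifting over $W$.
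\end{thm}

We begin by choosing coordinates on cohomology. The modules $H^i(C_0)$ are finitely generated. Hence $C_0$ is quasi-isomorphic to a complex $(M,d)$ of finite free $W$-modules with $d\equiv0$ modulo $p$. We then have $\bar H^i=M^i/p$, and $Z_a$ consists of the reductions of those $x\in M^n$ with $dx\in p^aM^{n+1}$. The chain
\[
\bar H^n=Z_1\supseteq Z_2\supseteq\cdots
\]
stabilizes at the reduction $Z_\infty$ of $\ker d$.

Any two filtrations of a finite-dimensional vector space have a common adapted basis. So we may choose a basis $(\bar x_j)$ of $\bar H^n$ such that $\bar F^n$ and all the $Z_a$ are spanned by subsets of it. Let $a_j\leq\infty$ be maximal with $\bar x_j\in Z_{a_j}$. Choose lifts $x_j\in M^n$ with
\[
dx_j=p^{a_j}y_j\quad\text{if }a_j<\infty,\qquad dx_j=0\quad\text{if }a_j=\infty.
\]

\begin{lemma}\label{lemma:indep}
The elements $y_j$ are linearly independent modulo $p$.
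\end{lemma}
\begin{proof}
Suppose that $\sum\lambda_jy_j\equiv0$ modulo $p$, where the sum is non-empty and the $\lambda_j$ are units. Let $a$ be the largest $a_j$ that occurs. Then $x=\sum\lambda_jp^{a-a_j}x_j$ satisfies $dx\in p^{a+1}M^{n+1}$. Its reduction $\sum_{a_j=a}\bar\lambda_j\bar x_j$ thus lies in $Z_{a+1}$, contrary to the choice of basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be the set of indices $j$ with $a_j<\infty$ and $\bar x_j\notin\bar F^n$, and put
\[
\Gamma=\ker d+\sum_{j\in\Sigma}p^2Wx_j\subseteq M^n.
\]
We construct compatible liftings with volume form over $W_m$, for $m\geq2$, whose periods are represented by elements of $\Gamma$. For $m=2$ we use Corollary \ref{cor:start}.

Suppose that $(Y,\eta_Y)$ has been constructed over $W_m$, with period represented by
\[
\gamma=\gamma_0+\sum_{j\in\Sigma}c_jx_j,\qquad d\gamma_0=0,\quad c_j\in p^2W.
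\]
Then $d\gamma=\sum c_jp^{a_j}y_j$ is divisible by $p^m$. By Lemma \ref{lemma:indep}, so is each $c_jp^{a_j}$. We claim that each of them is divisible by $p^{m+1}$.

If not, let $\Sigma'$ be the non-empty set of $j\in\Sigma$ for which $c_j$ has valuation exactly $m-a_j$. Let $a$ be the largest $a_j$ with $j\in\Sigma'$. Since the $c_j$ are divisible by $p^2$, we have $a+2\leq m$. In particular, $(X,D)$ lifts over $W_{a+2}$. The element
\[
z=p^{a-m}\sum_{j\in\Sigma'}c_jx_j
\]
lies in $M^n$ and is a cocycle modulo $p^a$. By Proposition \ref{prop:period}(\ref{item:in}),
\[
\beta_a(z)=\beta_m(\gamma)\in\bar F^{n+1}.
\]
Corollary \ref{cor:strict} now shows that the reduction of $z$ lies in $\bar F^n+Z_{a+1}$. But this reduction is a non-zero combination of basis vectors belonging to neither $\bar F^n$ nor $Z_{a+1}$. This contradiction proves the claim.

Thus $d\gamma\equiv0$ modulo $p^{m+1}$, and $\beta_m[\eta_Y]=0$. Let $w$ be as in Proposition \ref{prop:period}(\ref{item:ext}). It reduces to the class of $\gamma$, so it is represented by $\gamma+p^mx$ for some $x\in M^n$. After changing $w$ by an element of $p^m\bar F^n$, we may assume that $x$ is a combination of those $x_j$ with $\bar x_j\notin\bar F^n$. Each such $x_j$ either lies in $\ker d$ or has $j\in\Sigma$. Since $m\geq2$, we obtain $\gamma+p^mx\in\Gamma$. An extension of $(Y,\eta_Y)$ with this period completes the induction.
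\end{proof}

\begin{rem}\label{rem:limits}
The bound $n<p$ is used through \eqref{eq:pd}, to define the maps $\Phi$ and $\rho$. The normal crossings hypothesis provides a de Rham complex which has finite-dimensional cohomology and satisfies the Cartier isomorphism. We cannot remove it by passing to a log resolution, since $\sigma$ may acquire poles along the exceptional divisors. The multiplicities of $B$ would then exceed $q-1$, and the construction of \S\ref{sec:crystal} would no longer apply.
\end{rem}

\subsection{Projective Liftings}
In the remainder of the paper, $X$ is a smooth projective variety of dimension $n$, with $2\leq n<p$.

\begin{cor}\label{cor:proj}
Suppose that $X$ has a splitting whose divisor is supported on a normal crossings divisor $D$. Let $L_1,\ldots,L_l$ be line bundles on $X$. Then $(X,D)$ has a projective lifting over $W$ to which all the $L_i$ extend.
\end{cor}
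\begin{proof}
After enlarging the list, we may assume that $L_1$ is ample. Write $L_i\cong\cO_X(H_i-H_i')$ with $H_i$ and $H_i'$ general very ample divisors. By Bertini's theorem, they are smooth and $D+\sum(H_i+H_i')$ has normal crossings. Apply Theorem \ref{thm:main} to this larger divisor. The $H_i$ and $H_i'$ lift to relative Cartier divisors, so the $L_i$ lift. Since $L_1$ is ample, Grothendieck's existence theorem algebraizes the lifting along with its divisors and line bundles.
\end{proof}

\begin{cor}\label{cor:logcy}
Let $D\in|-K_X|$ be a simple normal crossings divisor. Suppose that some minimal stratum $Z$ of $D$ is Frobenius split; for instance, $Z$ may be a point or an ordinary elliptic curve. Then $(X,D)$ has a projective lifting over $W$.
\end{cor}
\begin{proof}
Let $t$ be a section of $\omega_X^{-1}$ with divisor $D$, and let $\tau:F_*\cO_X\to\cO_X$ correspond to $t^{p-1}$. The Cartier operator commutes with residues. Hence $\tau$ preserves the ideal of $Z$, and the induced map on $Z$ corresponds to a nowhere vanishing section of $\omega_Z^{1-p}$. This map spans the one-dimensional space $\Hom(F_*\cO_Z,\cO_Z)$. Since $Z$ is split, the constant $\tau(1)$ is non-zero. So $(p-1)D$ is the divisor of a splitting, and Corollary \ref{cor:proj} applies.
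\end{proof}

\begin{cor}\label{cor:smooth}
Suppose that $X$ is Frobenius split and that $|(1-q)K_X|$ has a smooth member for some $q=p^e>1$. Then $X$ has a projective lifting over $W$.
\end{cor}
\begin{proof}
The sections $\tau$ of $\omega_X^{1-q}$ with smooth divisor form a non-empty open set, as do those with $\tau(1)\neq0$. After rescaling, a section in both sets is a splitting to which Corollary \ref{cor:proj} applies.
\end{proof}

Liftings descend along suitable contractions, by an argument found for example in \cite{CvS}.

\begin{cor}\label{cor:sing}
Let $X$ be as in Corollary \ref{cor:proj}, and let $f:X\to Z$ be a morphism to a projective variety with $f_*\cO_X=\cO_Z$ and $R^1f_*\cO_X=0$. Then $Z$ lifts to a flat projective scheme over $W$.
\end{cor}
\begin{proof}
Let $L$ be ample on $Z$. By Corollary \ref{cor:proj}, there are compatible liftings $(X_m,L_m)$ of $(X,f^*L)$ over $W_m$. Since $R^1f_*\cO_X=0$, induction on $m$ shows that $(Z,f_*\cO_{X_m})$ is a flat lifting of $Z$. Likewise $R^1f_*f^*L=0$, so $f_*L_m$ is a line bundle lifting $L$. We conclude by Grothendieck's existence theorem.
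\end{proof}

\subsection{Group Actions}
\begin{cor}\label{cor:group}
Let $X$ have a splitting $\sigma$ whose divisor is supported on a normal crossings divisor $D$. Let $G$ be a finite group acting on $X$ and preserving $D$ and $\Div\sigma$. Then $(X,D)$ has a $G$-equivariant formal lifting over $W$. If $n+1<p$, it has a $G$-equivariant projective lifting.
\end{cor}
\begin{proof}
Each element of $G$ multiplies $\sigma$ by a scalar, and this scalar is $1$ because $\sigma(1)=1$. So $\sigma$ descends to a splitting of the stack $[X/G]$. By Theorem \ref{thm:main}, the pair $([X/G],[D/G])$ has a formal lifting. The \'etale $G$-torsor $X\to[X/G]$ extends uniquely to this lifting, which proves the first claim.

Now assume $n+1<p$. Let $L$ be a $G$-linearized ample line bundle, and let $X'=\PP(\cO_X\oplus L)$. Let $D'$ be the union of the preimage of $D$ with the two natural sections $X_0$ and $X_\infty$. If $t$ is a local fiber coordinate, then $\sigma\cdot(dt/t)^{1-q}$ defines a $G$-invariant splitting of $X'$ whose divisor is supported on $D'$. By the first claim, $(X',D')$ has a $G$-equivariant formal lifting.

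The component lifting $X_0$, together with its intersection with the remaining components, is an equivariant formal lifting of $(X,D)$. Its normal bundle lifts $L$ or $L^{-1}$. This lifting is therefore algebraizable and projective, and so is equipped with an algebraic action of $G$.
\end{proof}

\end{document}
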